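\documentclass[3p,number]{elsarticle}

\title{Aspherical manifolds with center and no circle action: dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\UNil}{\mathrm{UNil}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\bdry}{\partial}
\newcommand{\longra}{\longrightarrow}
\newcommand{\wt}[1]{\widetilde{#1}}

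\begin{document}

\begin{abstract}
We construct a closed smooth aspherical 5-manifold whose fundamental group has infinite cyclic center, such that no closed topological manifold of its homotopy type admits a non-trivial circle action. Thus the Conner--Raymond Conjecture is false in dimension 5. This was predicted by Cappell, Weinberger, and Yan, whose counterexamples begin in dimension 6.

The 5-manifold is the mapping torus of a homeomorphism of a closed smooth aspherical 4-manifold with word-hyperbolic fundamental group. The square of this homeomorphism is homotopic to the identity, but its homotopy class is realized by no involution, on any manifold of the same homotopy type.
\end{abstract}

\begin{keyword}
aspherical manifold \sep circle action \sep Conner--Raymond Conjecture \sep Nielsen realization \sep neck exchange \sep $s$-cobordism
\end{keyword}

\maketitle

\section{Introduction}

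\subsection{Circle actions---dimension five}

Throughout, group actions are only assumed to be continuous. If the circle acts non-trivially on a closed aspherical manifold, then by work of A.~Borel \cite{Borel} and of P.~Conner and F.~Raymond \cite{CR}, an orbit represents a non-trivial central element of the fundamental group. The converse was proposed in \cite[p.~229]{CR}.

\begin{conj}[Conner--Raymond]\label{conj:CR}
A closed aspherical manifold whose fundamental group has non-trivial center admits a non-trivial circle action.
\end{conj}

It is true in dimension 3, by the solution of the Seifert fiber space conjecture \cite{CJ, Gabai}. It is false in high dimensions. We quote the arXiv version of \cite{CWY}.

\begin{thm}[Cappell--Weinberger--Yan]\label{thm:CWY}
For $n=6$ and for all $n \geq 8$, there is a closed aspherical $n$-manifold whose fundamental group has infinite cyclic center and which admits no non-trivial circle action.
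\end{thm}

These authors state their belief that examples exist in every dimension $n \geq 5$. Their construction starts from an exotic involution on the torus $T^{n-2}$, produced by surgery from one of Cappell's $\UNil$ groups, and so it requires $n - 2 \geq 4$. Our Main Theorem supplies the five-dimensional case.

\begin{thm}\label{thm:main}
There is a closed orientable smooth aspherical 5-manifold $M$ with the following properties.
\begin{enumerate}
\item The center of $\pi_1(M)$ is infinite cyclic.
\item No closed topological manifold homotopy equivalent to $M$ admits a non-trivial circle action.
\item More generally, let $B$ be a closed orientable aspherical manifold with centerless fundamental group. Then no closed topological manifold homotopy equivalent to $M \times B$ admits a non-trivial circle action.
\end{enumerate}
\end{thm}

Take $B$ to be a closed orientable hyperbolic manifold of dimension $n-5 \geq 2$, and use Theorem~\ref{thm:CWY} for $n=6$. This gives the full range predicted in \cite{CWY}.

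\begin{cor}
Conjecture~\ref{conj:CR} is false in every dimension $n \geq 5$.\qed
\end{cor}

The use of a homology neck is suggested by Q.~Khan's work on connected sums of 4-manifolds \cite{Khan}, which builds on S.~Weinberger's homology splitting \cite{Weinberger}. There, a 3-dimensional neck is allowed to change within its homology type. The change is repaired by attaching cobordisms, the conclusion is drawn up to $h$- or $s$-cobordism, and Freedman's theory is needed only for small fundamental groups. We carry out a loosely analogous neck exchange in the presence of an involution, and we find that the repair cannot be made equivariantly.

There are three steps. First, we exchange the boundary $S^1 \times S^2$ of $S^1 \times D^3$ for a homology $S^1 \times S^2$ with an involution whose two fixed circles have linking number $\pm 4$ (Thm.~\ref{thm:neck}). The new neck still bounds a homotopy circle, and the involution extends over it up to $s$-cobordism. Second, we close up this filling by reflections. The linking number becomes the intersection number of two homology classes, carried by the centralizers of two square roots of the central element. Third, a circle action would push these two classes apart (Thm.~\ref{thm:disjoint}). No $L$-theory is used.

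\begin{rem}
Several other ideas are borrowed. Gluing equivariant pieces by a non-equivariant map is due to J.~Block and S.~Weinberger \cite{BW}, and passing to the mapping torus is the strategy of \cite{CWY}. Our filling is a variant, with fundamental group $\Z$, of the manifolds of B.~Mazur \cite{Mazur} and S.~Akbulut \cite{Akbulut}. Such pieces were inserted into M.~Davis's reflection trick \cite{Davis} by Davis, Hayden, Huang, Ruberman, and Sunukjian \cite{DHHRS} in order to produce exotic smooth structures. Linking numbers associated to the axis of an involution underlie M.~Sakuma's concordance invariant of strongly invertible knots \cite{Sakuma}. The use of Smith theory on the universal cover goes back to \cite{Borel, CR}.
\end{rem}

\begin{rem}
A double cover of $M$ is homotopy equivalent to a product with $S^1$. We prove nothing about Conjecture~\ref{conj:CR} in dimension 4, which is now the only remaining dimension.
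\end{rem}

\subsection{Nielsen realization---dimension four}

Nielsen asked whether a homeomorphism of a surface, some power of which is homotopic to the identity, can be deformed to a periodic one. The answer is yes, even for finite groups of homotopy classes \cite{Kerckhoff}. For aspherical manifolds in general there is an algebraic obstruction coming from the center \cite{RS}. Centerless counterexamples were found in \cite{BW}, and their extension in \cite{CWY} begins in dimension 5. Positive results in high dimensions, for word-hyperbolic groups, are due to J.~Davis and W.~L\"uck \cite{DL} and to C.~Kremer \cite{Kremer}.

\begin{defn}
A map $H: N \to N$ of a closed manifold is \textbf{realizable by an involution} if there exist a closed topological manifold $N'$, a homotopy equivalence $f: N' \to N$, and a homeomorphism $\theta: N' \to N'$ such that $\theta^2=\id$ and $f \circ \theta \simeq H \circ f$.
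\end{defn}

\begin{thm}\label{thm:nielsen}
There exist a closed orientable smooth aspherical 4-manifold $N$ and an orientation-preserving homeomorphism $H: N \to N$ such that:
\begin{enumerate}
\item the group $\pi := \pi_1(N)$ is word-hyperbolic and centerless,
\item $H^2$ is homotopic to the identity, and
\item $H$ is not realizable by an involution.
\end{enumerate}
The manifold $M$ of Theorem~\ref{thm:main} is homeomorphic to the mapping torus of $H$.
\end{thm}

For word-hyperbolic groups, dimension 4 is the least possible: in dimension 3, geometrization and Mostow rigidity realize every outer automorphism by an isometry. The next statement concerns the Manifold Model Question of \cite{DL}.

\begin{cor}\label{cor:model}
The group $\pi$ has index two in a word-hyperbolic group $\Gamma = \pi \rtimes \Z/2$ with the following property. If $B$ is a closed orientable aspherical manifold of dimension $b \geq 0$ with centerless fundamental group, then $\Gamma \times \pi_1(B)$ has no properly discontinuous action on a contractible manifold of dimension $4+b$.
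\end{cor}

\begin{rem}
Two recent preprints of OpenAI should be compared. One constructs a 4-dimensional Poincar\'e duality group with no manifold model \cite{OpenAI_PD}. The other constructs a closed aspherical topological 4-manifold with word-hyperbolic group, and an outer automorphism of order two that is induced by \emph{no homeomorphism} \cite{OpenAI_Borel}. The latter yields a torsionfree analogue of the case $b=0$ of Corollary~\ref{cor:model}. It does not address Nielsen's question for homeomorphisms, which is the subject of Theorem~\ref{thm:nielsen}. One might also seek a 5-dimensional counterexample to Conjecture~\ref{conj:CR} by multiplying the group of \cite{OpenAI_PD} by $\Z$; we have not seen this carried out. Those preprints rest on the non-existence of certain 4-manifolds with free fundamental group, and we use neither of them. Our obstruction is homological, which is why it survives the products in Theorem~\ref{thm:main}(3).
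\end{rem}

The paper is arranged as follows. Section~\ref{sec:mirrors} sets up the reflection construction. The obstruction is established in Section~\ref{sec:smith} and the neck is built in Section~\ref{sec:neck}. The results above are then proved in Sections~\ref{sec:circle_proofs}--\ref{sec:nielsen_proofs}. We write $\cT(f) := P \times [0,1]/(x,1) \sim (f(x),0)$ for the mapping torus of a map $f: P \to P$.

\section{The language of mirrored spaces}\label{sec:mirrors}

We use Davis's construction \cite{Davis, DavisBook} in a form compatible with an involution of the boundary.

\begin{defn}
Let $I$ be a finite set, and let $G := (\Z/2)^I$ have basis $\{e_i\}$. A \textbf{mirrored space} is a space $P$ with closed subsets $P_i$ for $i \in I$. For $x \in P$, let $G_x$ be the subgroup generated by those $e_i$ with $x \in P_i$. The \textbf{reflection space} is
\[
\cR(P) ~:=~ (G \times P)/\!\sim, \qquad (w,x) \sim (w',x) \iff w-w' \in G_x.
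\]
The image of $\{w\} \times P$ is a \textbf{chamber}. We identify $P$ with the chamber $w=0$. The \textbf{folding map} $\cR(P) \to P$ is the retraction that forgets $w$.
\end{defn}

A map $f: P \to Q$ with $f(P_i) \subseteq Q_i$ for all $i$ induces a map $\cR(f): \cR(P) \to \cR(Q)$. The same holds for homotopies through such maps.

\begin{defn}
Let $\tau$ be a smooth involution of a closed 3-manifold $Y$. A PL triangulation $L$ of $Y$ is \textbf{admissible} if:
\begin{itemize}
\item $\tau$ is simplicial, and its fixed set is a subcomplex,
\item no edge joins a vertex $v$ to $\tau v$, and
\item $L$ is \textbf{flag-no-square}: pairwise adjacent vertices span a simplex, and every 4-cycle of edges has a diagonal.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:admissible}
Admissible triangulations exist.
\end{lem}

\begin{proof}
By \cite{Illman}, there is a smooth triangulation for which $\tau$ is simplicial. Let $K$ be its barycentric subdivision. Sending each barycenter to the dimension of its simplex defines a simplicial map $\kappa$ from $K$ to the standard 3-simplex. It is injective on each simplex, and $\kappa \circ \tau = \kappa$.

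Przytycki and \'Swi\k{a}tkowski \cite[Prop.~2.13]{PS} give a subdivision of the 3-simplex, symmetric on its boundary, such that applying it to each 3-simplex of a 3-dimensional complex produces a flag-no-square complex. Let $L$ be the pullback of this subdivision along $\kappa$. Then $L$ is flag-no-square and $\tau$-invariant. If $x$ and $\tau x$ lie in one simplex of $K$, then they are equal, since $\kappa(x)=\kappa(\tau x)$. This gives the second condition. It also shows that a $\tau$-invariant simplex of $K$ is fixed pointwise, which gives the first.
\end{proof}

Now suppose $Y = \bdry F$ for a compact smooth 4-manifold $F$, and let $L$ be admissible. For a vertex $v$ of $L$, let $Y_v$ be its closed star in the barycentric subdivision of $L$. Let $I$ be the set of $\tau$-orbits of vertices. We make $F$ a mirrored space by
\[
F_i ~:=~ \bigcup_{v \in i} Y_v \qquad (i \in I).
\]
Each mirror $F_i$ is $\tau$-invariant. Therefore every map $F \to F$ that extends $\tau$ induces a self-map of $\cR(F)$.

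Most of the next statement is standard. Similar hyperbolicity statements appear in \cite{AOS, OpenAI_Borel}; we include a proof of the one we need.

\begin{prop}\label{prop:reflection}
Suppose $F$ is orientable and homotopy equivalent to $S^1$, and $Y$ is connected with $\pi_1(Y) \to \pi_1(F)$ surjective. Then $\cR(F)$ is a closed orientable aspherical PL 4-manifold. Its fundamental group is word-hyperbolic and centerless.
\end{prop}

\begin{proof}
The vertices $v$ such that $Y_v$ contains a given point span a simplex of $L$, so they lie in distinct $\tau$-orbits. If there are $k$ of them, then near that point $F$ is PL homeomorphic to $\R^{4-k} \times [0,\infty)^k$, with the $k$ mirrors as its faces. The $2^k$ chambers there fit together to form $\R^4$. So $\cR(F)$ is a closed PL manifold. Orient the chamber $w$ by the sign $(-1)^{|w|}$, where $|w|$ is the number of non-zero coordinates. This orients $\cR(F)$.

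Let $\wt{F}$ be the universal cover of $F$, and let $\wt{L}$ be the lifted triangulation of $\bdry \wt{F}$. Being a covering of a flag complex, $\wt{L}$ is flag. Let $W$ be the right-angled Coxeter group with nerve $\wt{L}$, and set $\Lambda := W \rtimes \pi_1(F)$. By \cite[\S11.1]{DavisBook}, the space obtained by gluing copies of $\wt{F}$ indexed by $W$ is contractible. The group $\Lambda$ acts properly on it, and each isotropy group is conjugate to a subgroup generated by the vertices of a simplex. Consider the homomorphism $\Lambda \to G$ that kills $\pi_1(F)$ and sends a vertex of $\wt{L}$ lying over the orbit $i$ to $e_i$. It is injective on isotropy groups, and the quotient by its kernel is $\cR(F)$. Hence $\cR(F)$ is aspherical, and its fundamental group has finite index in $\Lambda$.

Next we show that $\Lambda$ is word-hyperbolic. Let $\Omega$ be the Davis complex of $W$. It is a simply connected cube complex with vertex set $W$ and all vertex links equal to $\wt{L}$. The group $\Lambda$ acts on its 1-skeleton with finitely many orbits of edges, with edge stabilizers of order two, and with vertex stabilizers conjugate to $\pi_1(F) \cong \Z$.

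Give each cube the metric of a regular hyperbolic cube with small edge length. Since $L$ is finite and flag-no-square, the corresponding link metric on $L$ is $\CAT(1)$, by a lemma of Gromov \cite[Appendix~I.6]{DavisBook}. Then the covering $\wt{L}$ is $\CAT(1)$ as well: it is locally $\CAT(1)$, and a closed geodesic of length less than $2\pi$ would project to a closed local geodesic of that length in $L$. So $\Omega$ is $\CAT(-1)$ \cite[\S II.5]{BH}. As there are finitely many shapes of cells, the 1-skeleton of $\Omega$ is a hyperbolic graph.

This graph is also \emph{fine}: each edge lies in only finitely many circuits of a given length $n$. Indeed, a trivial word of length $n$ in $W$ is reduced to the empty word by cancellations and at most $n^2$ commutations. So a circuit of length $n$ bounds a disc diagram with at most $n^2$ squares. The diagram is a non-singular disc because the circuit is embedded. Each edge of $\Omega$ lies in finitely many squares, because $\wt{L}$ is locally finite. Hence only finitely many such diagrams contain a given edge.

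By Bowditch's characterization \cite[Defn.~2]{Bowditch}, an action on a connected fine hyperbolic graph with finite edge stabilizers and finitely many edge orbits makes $\Lambda$ hyperbolic relative to its vertex stabilizers. These are infinite cyclic, so $\Lambda$ is word-hyperbolic \cite[Cor.~2.41]{Osin}. Thus $\pi_1\cR(F)$ is a torsionfree word-hyperbolic group. It is not cyclic, as it has cohomological dimension 4. Therefore its center is trivial.
\end{proof}

\section{A Smith-type disjointness theorem}\label{sec:smith}

In this section, $P$ is a closed oriented aspherical topological $n$-manifold, $q: \wt{P} \to P$ is its universal cover, and $\Pi$ is the group of deck transformations.

\begin{defn}
A homology class of $P$ is \textbf{carried by} a subgroup $A \leq \Pi$ if it lies in the image of the map induced by the covering $\wt{P}/A \to P$.
\end{defn}

\begin{thm}\label{thm:disjoint}
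Suppose the center of $\Pi$ is infinite cyclic with generator $c$. Let $a_0, a_1 \in \Pi$ be non-conjugate elements with $a_0^2 = a_1^2 = c$. For $j=0,1$, let $z_j \in H_{n_j}(P;\Z)$ be carried by the centralizer of $a_j$, where $n_0+n_1=n$. If $P$ admits a non-trivial circle action, then the intersection number $z_0 \cdot z_1$ is zero.
\end{thm}

The fixed sets of topological actions may be wild, so we work with their neighborhoods. Also, our application has $z_0 \cdot z_1$ even, so we need coefficients in $\Z/2^m$ for $m>1$.

\begin{lem}\label{lem:carry}
Let $p$ be a prime, and let $R := \Z/p^m$. Let $\iota$ be a homeomorphism of $\wt{P}$ with $\iota^p=\id$ that commutes with a subgroup $A \leq \Pi$. Let $\Phi$ be its fixed set, and let $U \subseteq P$ be an open set containing $q(\Phi)$. Then every class in $H_*(P;R)$ carried by $A$ lies in the image of $H_*(U;R)$.
\end{lem}

\begin{proof}
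Smith's theorem states that if $\Z/p$ acts on a finite-dimensional paracompact space with the mod $p$ \v{C}ech cohomology of a point, then the fixed set also has the mod $p$ \v{C}ech cohomology of a point \cite[\S III.7]{Bredon}. This applies to $\Phi \subseteq \wt{P}$. By the coefficient sequences $0 \to \Z/p \to \Z/p^{k+1} \to \Z/p^k \to 0$ and induction, $\Phi$ has the \v{C}ech cohomology of a point with coefficients in $R$.

The group $A$ acts freely and properly discontinuously on $\wt{P}$ and on the closed subset $\Phi$. So the inclusion induces an isomorphism of Cartan--Leray spectral sequences in sheaf cohomology \cite[\S5.2]{Grothendieck}, and hence an isomorphism
\[
H^*(\wt{P}/A;R) \longra \check{H}^*(\Phi/A;R).
\]
Let $U_A$ be the preimage of $U$ in $\wt{P}/A$. This isomorphism factors through $H^*(U_A;R)$. Therefore the restriction $H^*(\wt{P}/A;R) \to H^*(U_A;R)$ is injective.

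The ring $R$ is self-injective, so $H^*(-;R) = \Hom_R(H_*(-;R),R)$ on manifolds, and every non-zero $R$-module has a non-zero homomorphism to $R$. It follows that $H_*(U_A;R) \to H_*(\wt{P}/A;R)$ is surjective. Now project to $P$.
\end{proof}

We recover a classical fact \cite{Borel, CR}.

\begin{lem}[Borel]\label{lem:borel}
A periodic homeomorphism of $\wt{P}$ that commutes with $\Pi$ is the identity.
\end{lem}

\begin{proof}
Otherwise some power $\iota$ of it has prime order $p$. The fixed set $\Phi$ of $\iota$ is $\Pi$-invariant and is not all of $\wt{P}$. So $q(\Phi)$ misses some point $x \in P$. By Lemma~\ref{lem:carry} with $A=\Pi$, the mod $p$ fundamental class of $P$ comes from $H_n(P-\{x\};\Z/p)$. But this group is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disjoint}]
Regard the circle action as a flow of period one, and lift it to a flow $\{\varphi_s\}_{s \in \R}$ on $\wt{P}$. The lifted flow commutes with $\Pi$, since $\R$ is connected. So $\varphi_1$ is a central deck transformation: $\varphi_1 = c^k$ for some $k \in \Z$. If $k=0$, then Lemma~\ref{lem:borel} gives $\varphi_s=\id$ for all rational $s$, and the action is trivial. Hence $k \neq 0$. Put $\psi_s := \varphi_{s/k}$. Then $(c^{-1}\psi_1)^k = \id$, so $\psi_1 = c$ by Lemma~\ref{lem:borel}.

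For $j=0,1$, define
\[
\iota_j ~:=~ a_j^{-1} \circ \psi_{1/2}, \qquad \Phi_j ~:=~ \{ x \in \wt{P} \mid \psi_{1/2}(x) = a_j x \}.
\]
Then $\iota_j^2 = c^{-1}\psi_1 = \id$. The map $\iota_j$ commutes with the centralizer of $a_j$, and $\Phi_j$ is its fixed set.

We claim that $q(\Phi_0)$ and $q(\Phi_1)$ are disjoint compact sets. Let $E \subseteq P$ be the fixed set of the homeomorphism of $P$ covered by $\psi_{1/2}$. It is compact. For each $x \in q^{-1}(E)$ there is a unique $g(x) \in \Pi$ with $\psi_{1/2}(x) = g(x)x$. The function $g$ is locally constant, and $g(\gamma x) = \gamma g(x)\gamma^{-1}$ for all $\gamma \in \Pi$. So the conjugacy class of $g$ is a locally constant function on $E$. The set $q(\Phi_j)$ is exactly where this function equals the class of $a_j$. Since $a_0$ and $a_1$ are not conjugate, the claim follows.

Choose disjoint open sets $U_j \supseteq q(\Phi_j)$. By Lemma~\ref{lem:carry}, for each $m \geq 1$ the reduction of $z_j$ modulo $2^m$ comes from $U_j$. So the Poincar\'e duals of these reductions have disjoint compact supports, and their cup product vanishes. Thus $z_0 \cdot z_1$ is divisible by $2^m$ for every $m$.
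\end{proof}

\section{A neck exchange with linked axes}\label{sec:neck}

The standard involution on $S^1 \times S^2$ that reflects both factors has two fixed circles, and they are unlinked. Here is its replacement.

\begin{thm}\label{thm:neck}
There exist a compact oriented smooth 4-manifold $F$, with connected boundary $Y$, and an orientation-preserving smooth involution $\tau$ of $Y$ such that:
\begin{enumerate}
\item $F$ is homotopy equivalent to $S^1$.
\item The fixed set of $\tau$ consists of two circles $C_0, C_1$. They are null-homologous in $Y$, and $\lk_Y(C_0,C_1) = \pm 4$.
\item There is a path $\beta$ in $Y$, from a point $y_0 \in C_0$ to a point $y_1 \in C_1$, such that the loop $t := \beta \cdot (\tau\beta)^{-1}$ generates $\pi_1(F)$.
\item The involution $\tau$ extends to a homeomorphism $h: F \to F$. The mapping torus $\cT(h)$ has a smooth structure that extends the natural one on $\cT(\tau)$.
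\end{enumerate}
\end{thm}

\begin{proof}
The construction takes five steps.

\emph{First, we choose two unknots.} Let $\Sigma_0, \Sigma_1$ be copies of the unit sphere in $\C^2$, each bounding its unit ball. Give them the involution $\tau(z,w) := (-z,w)$, with fixed circle $C_j := \Sigma_j \cap \{z=0\}$. For $n=1,2$, the curve $K^n := S^3 \cap \{z=w^n\}$ is an $(n,1)$ torus knot, hence an unknot. The complex disc $\{z=w^n\}$ meets each of $\{z=0\}$ and $\{z=-w^n\}$ only at the origin, with multiplicity $n$. So $K^n$ has linking number $n$ with the fixed circle and with $\tau K^n$. Here and below, the image of an oriented curve under $\tau$ has the image orientation.

Let $K_0 := K^1 \subset \Sigma_0$. In $\Sigma_1$, choose an arc $\gamma$ from $K^2$ to $\tau K^2$ that misses $C_1$ and $\tau\gamma$, and whose interior misses both knots. Push a thin finger of $K^2$ along $\gamma$ and through $\tau K^2$, so as to lower their linking number by one. Call the result $K_1$. It is isotopic to $K^2$ in $\Sigma_1 - C_1$, so it is an unknot. The image of the finger under $\tau$ makes a second clasp of the same sign, because $\tau$ preserves orientation. Thus:
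\begin{equation}\label{eq:knots}
\lk(K_0,C_0) = 1, \quad \lk(K_0,\tau K_0) = 1, \qquad \lk(K_1,C_1) = 2, \quad \lk(K_1,\tau K_1) = 0.
\end{equation}

\emph{Second, we join them in $S^1 \times S^2$.} Let $\Delta_j \subset \Sigma_j$ be an embedded disc bounded by $K_j$ and transverse to $C_j$ and $\tau K_j$. Choose a point of $K_j$ whose image under $\tau$ is not in $\Delta_j$. Let $B_j$ be a small 3-ball around it that meets $\Delta_j$ in a standard half-disc. We may assume that $B_j$ misses $C_j \cup \tau K_j$, and that $\tau B_j$ misses $\Delta_j \cup B_j$.

Join the two 4-balls by a 1-handle attached along $B_0$ and $B_1$, compatibly with orientations. Attach a second 1-handle along $\tau B_0$ and $\tau B_1$ by the image of the attaching map. The result $V_0$ is diffeomorphic to $S^1 \times D^3$. The involution $\tau$ extends to $V_0$, interchanging the two handles. On $Y_0 := \bdry V_0$ its fixed set is $C_0 \sqcup C_1$.

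We attach the first handle so that $\Delta_0$ and $\Delta_1$ join across it to form an embedded disc $\Delta \subset Y_0$, with oriented boundary $J := K_0 \# K_1$. Put $J' := \tau J$. The four curves $J, J', C_0, C_1$ are disjoint and null-homologous in $Y_0$. By \eqref{eq:knots} and symmetry, their linking numbers in $Y_0$ are:
\begin{equation}\label{eq:link}
\begin{gathered}
\lk(J,J') = 1, \qquad \lk(C_0,C_1) = 0,\\
\lk(J,C_0) = \lk(J',C_0) = 1, \qquad \lk(J,C_1) = \lk(J',C_1) = 2.
\end{gathered}
\end{equation}
Choose $y_j \in C_j$, and a path $\beta$ in $Y_0 - (J \cup J')$ from $y_0$ to $y_1$ that runs once over the first handle and misses the second. Then $t := \beta \cdot (\tau\beta)^{-1}$ generates $\pi_1(V_0)$.

\emph{Third, we exchange the neck.} Attach 2-handles to $V_0$ along $J$ and $J'$ with their Seifert framings, using thin tubular neighborhoods interchanged by $\tau$. Call the result $V$, and put $Y := \bdry V$. The involution extends to $V$, interchanging the 2-handles. Its fixed set in $Y$ is still $C_0 \sqcup C_1$.

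Let $\mu, \mu', \nu$ be meridians of $J, J', C_1$. The group $H_1(Y_0 - (J \cup J' \cup C_1))$ is free abelian on $t, \mu, \mu', \nu$. In it, a curve that is null-homologous in $Y_0$ is the combination of $\mu,\mu',\nu$ given by its linking numbers. By \eqref{eq:link}, the framing curves of $J$ and $J'$ represent $\mu'+2\nu$ and $\mu+2\nu$, and $C_0$ represents $\mu+\mu'$. So $H_1(Y - C_1)$ is free abelian on $t$ and $\nu$, and in this group
\[
[C_0] ~=~ \mu + \mu' ~=~ -4\nu.
\]
A Seifert push-off of $C_1$ represents $2\mu+2\mu' = -8\nu$. Since $\nu=0$ in $H_1(Y)$, both circles are null-homologous in $Y$, and their linking number is $\pm 4$. This proves (2).

\emph{Fourth, we fill the new neck.} The handle on $J$ is attached along the boundary of the disc $\Delta$ with the Seifert framing. So its union with $V_0$ is a boundary connected sum $V_0 \,\natural\, (S^2 \times D^2)$. Let $\Theta$ be the core 2-sphere, formed from a push-in of $\Delta$ and the core of the handle. Define $F$ to be the result of surgery on $\Theta$ in the interior of $V$. Then $\bdry F = Y$, and
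\[
F ~=~ \left( V_0 \,\natural\, (D^3 \times S^1) \right) ~\cup~ (\text{a 2-handle along } J').
\]
The manifold in parentheses is homotopy equivalent to $S^1 \vee S^1$. Its fundamental group is that of $Y_0 - J$, which is free on $t$ and a meridian $x$ of $J$.

To compute the class of $J'$, cut $Y_0$ along the belt sphere of the second 1-handle. We obtain $\Sigma_0 \# \Sigma_1$ with two balls removed, in which $J$ is an unknot. The complement of $J$ in this piece has fundamental group $\langle x \rangle \cong \Z$, so loops in it are determined by their linking number with $J$. The curve $J'$ is cut into two arcs. Each arc has both ends on one boundary sphere. Closed up along these spheres, they become $\tau K_0$ and $\tau K_1$, which represent $x^1$ and $x^0$ by \eqref{eq:knots}. The second loop is trivial, so $J'$ is conjugate to $x$ in the free group $\langle x,t \rangle$. Therefore $F$ is homotopy equivalent to $S^1$, and $t$ generates $\pi_1(F)$. This proves (1) and (3).

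\emph{Fifth, we attach cobordisms.} Let $\Theta' := \tau\Theta$, with the image framing, and let $F'$ be the result of surgery on $\Theta'$ in $V$. The involution of $V$ induces a diffeomorphism $\hat\tau: F \to F'$ that restricts to $\tau$ on $Y$. Define
\[
Z ~:=~ (V \times [0,1]) ~\cup~ (\text{a 3-handle along } \Theta \times 0) ~\cup~ (\text{a 3-handle along } \Theta' \times 1).
\]
This is a smooth cobordism from $F$ to $F'$, equal to $Y \times [0,1]$ over the boundary. The discs $\Delta$ and $\tau\Delta$ give a homotopy equivalence $V \simeq V_0 \vee S^2 \vee S^2$, under which the two spheres are $\Theta$ and $\Theta'$. Hence $Z \simeq S^1$, and $t$ generates $\pi_1(Z)$. The loop $t$ also generates $\pi_1(F)$ and $\pi_1(F')$. So both ends of $Z$ are included by homotopy equivalences. Since $\Wh_1(\Z)=0$, the cobordism $Z$ is an $s$-cobordism.

By Freedman--Quinn \cite[Thm.~7.1A]{FQ}, a compact 5-dimensional $s$-cobordism with fundamental group $\Z$ has a topological product structure extending a given one over the boundary. So there is a homeomorphism $F \times [0,1] \to Z$ that is the identity on $(F \times 0) \cup (Y \times [0,1])$. Let $k: F \to F'$ be its restriction to $F \times 1$, and put
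\[
h ~:=~ \hat\tau^{-1} \circ k ~:~ F \longra F.
\]
Then $h$ extends $\tau$. The product structure identifies $\cT(h)$ with the smooth manifold obtained from $Z$ by gluing $F'$ to $F$ along $\hat\tau^{-1}$. Its boundary is $\cT(\tau)$. This proves (4).
\end{proof}

\section{Proofs for circle actions}\label{sec:circle_proofs}

Fix the data of Theorem~\ref{thm:neck} and an admissible triangulation $L$ of $Y$. Give $F$ the mirrors of Section~\ref{sec:mirrors}. Define
\[
N ~:=~ \cR(F), \qquad H ~:=~ \cR(h), \qquad M ~:=~ \cT(H).
\]
By Proposition~\ref{prop:reflection}, $N$ is a closed orientable aspherical PL 4-manifold, and $\pi := \pi_1(N,y_0)$ is word-hyperbolic and centerless. The homeomorphism $H$ preserves orientation, since $\tau$ does. So $M$ is a closed orientable aspherical 5-manifold.

\begin{lem}\label{lem:smooth}
The manifolds $N$ and $M$ admit smooth structures.
\end{lem}

\begin{proof}
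Give $X := \cT(h)$ the mirrors $X_i := \cT(\tau|F_i) \subset \bdry X$. Then $M = \cR(X)$. By Theorem~\ref{thm:neck}(4), the manifold $X$ is smooth. The PL structure that $Y$ induces on $\bdry X = \cT(\tau)$ is compatible with the smooth structure, so it extends over $X$ \cite[Thm.~10.6]{Munkres}. Near each boundary point, $X$ with its mirrors is PL homeomorphic to an open subset of $F \times \R$ with its mirrors. As in Proposition~\ref{prop:reflection}, it follows that $M$ is a PL manifold. PL manifolds of dimension at most 7 are smoothable \cite{HM}.
\end{proof}

Write $\Pi := \pi_1(M,y_0)$. The map $H$ fixes the points $y_0$ and $y_1$. Let $\ell_j$ be the loop $\{y_j\} \times [0,1]$ in $M$, and define elements of $\Pi$ by
\[
a_0 ~:=~ \ell_0, \qquad a_1 ~:=~ \beta \cdot \ell_1 \cdot \beta^{-1}, \qquad c ~:=~ a_0^2.
\]

\begin{lem}\label{lem:group}
The map $H^2$ is homotopic to the identity relative to $y_0$. The center of $\Pi$ is infinite cyclic, generated by $c$. Moreover $a_1^2 = c$, and $a_1$ is not conjugate to $a_0$.
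\end{lem}

\begin{proof}
The maps $h^2$ and $\id_F$ agree on $Y$. Since $F \simeq S^1$, the only obstruction to a homotopy between them relative to $Y$ lies in $H^1(F,Y;\Z) \cong H_3(F;\Z) = 0$. Applying $\cR$ to such a homotopy gives the first assertion. So the automorphism $\alpha := H_*$ of $\pi$ satisfies $\alpha^2=\id$. We have $\Pi = \pi \rtimes_\alpha \langle a_0 \rangle$, and $c$ is central.

The folding map induces an epimorphism $\rho: \pi \to \pi_1(F) = \Z$ with $\rho(t)=1$. Since $\tau(t) = (\tau\beta)\cdot\beta^{-1}$, we have $\alpha(t)=t^{-1}$ and $\rho \circ \alpha = -\rho$. In particular, $\alpha$ is not inner. Suppose $g a_0^m$ is central, with $g \in \pi$. Then $\alpha^m$ is inner, so $m$ is even. Hence $g$ is central in $\pi$, and so $g=1$. Thus $c$ generates the center.

The square $\beta \times [0,1]$ in $M$ shows that $\beta \cdot \ell_1 \simeq \ell_0 \cdot \tau\beta$. Therefore $a_1 = a_0 t^{-1}$, and
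\[
a_1^2 ~=~ a_0^2 \,(a_0^{-1} t^{-1} a_0)\, t^{-1} ~=~ a_0^2 ~=~ c.
\]
Finally, the reduction of $\rho$ modulo 2 is $\alpha$-invariant. So it extends to a homomorphism $\Pi \to \Z/2$ that kills $a_0$. This homomorphism does not kill $a_1$.
\end{proof}

Now we convert the linking number into an intersection number.

\begin{lem}\label{lem:classes}
There are classes $z_0 \in H_3(M;\Z)$ and $z_1 \in H_2(M;\Z)$, carried by the centralizers of $a_0$ and $a_1$ respectively, such that $z_0 \cdot z_1 = \pm 4$.
\end{lem}

\begin{proof}
Each $C_j$ is null-homologous in $Y$, hence null-homotopic in $F \simeq S^1$. Choose smooth maps $d_j: D^2 \to F$ that identify $\bdry D^2$ with $C_j$, send interior to interior, and are transverse to each other. Since $H_2(F)=0$, each $d_j$ is homologous, relative to its boundary, to a Seifert surface for $C_j$ in $Y$ pushed into a collar. Hence
\[
d_0 \cdot d_1 ~=~ \pm\lk_Y(C_0,C_1) ~=~ \pm 4.
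\]

The circle $C_j$ is a subcomplex of $L$. So a star $Y_v$ meets $C_j$ only if $v \in C_j$, and these stars cut $C_j$ into consecutive arcs. Pull back the mirrors of $F$ along $d_j$. Let $G_j \leq G$ be generated by the elements $e_{\{v\}}$, for the vertices $v \in C_j$. The chambers of the reflected disc that are labeled by $G_j$ form a closed connected surface
\[
S_j ~:=~ (G_j \times D^2)/\!\sim,
\]
oriented by the signs $(-1)^{|w|}$. The map $d_j$ induces a map $\sigma_j: S_j \to N$.

Any common point of the images of $\sigma_0$ and $\sigma_1$ folds to a common point of the images of $d_0$ and $d_1$. Such a point is interior to $F$, because $C_0$ and $C_1$ are disjoint. Distinct chambers have disjoint interiors, and $G_0 \cap G_1 = 0$. So all of the intersections occur in the chamber $w=0$. Thus, in $N$,
\begin{equation}\label{eq:surfaces}
\sigma_{0*}[S_0] \cdot \sigma_{1*}[S_1] ~=~ d_0 \cdot d_1 ~=~ \pm 4.
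\end{equation}

The homeomorphism $h$ fixes $C_j$ pointwise, and $\pi_2(F)=0$. So $d_j$ is homotopic to $h^{-1} \circ d_j$ relative to $\bdry D^2$. Applying $\cR$ gives a homotopy $\eta_{j,s}$ from $\sigma_j$ to $H^{-1} \circ \sigma_j$. It is stationary at the point of the chamber $w=0$ that maps to $y_j$; we call this point $y_j$ too. The formula $(u,s) \mapsto (\eta_{j,s}(u),s)$ defines a map over the circle
\[
f_j ~:~ S_j \times S^1 \longra M.
\]
It restricts to $\sigma_j$ on the fiber over $s=0$, and it sends $\{y_j\} \times S^1$ to $\ell_j$. The circle factor is central in $\pi_1(S_j \times S^1)$. So the image of this group centralizes $a_j$, where for $j=1$ we move the basepoint along $\beta$. Hence $f_j$ lifts to the covering of $M$ that corresponds to the centralizer of $a_j$. Define
\[
z_0 ~:=~ f_{0*}[S_0 \times S^1], \qquad z_1 ~:=~ f_{1*}[S_1 \times \{0\}].
\]
These classes are carried by the required centralizers. The class $z_1$ is the image of $\sigma_{1*}[S_1]$ under the inclusion of the fiber $N$. Since $f_0$ is a map over the circle, the intersection of $z_0$ with that fiber is $\pm\sigma_{0*}[S_0]$. So $z_0 \cdot z_1 = \pm 4$ by \eqref{eq:surfaces}.
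\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifold $M$ is smoothable by Lemma~\ref{lem:smooth}, and Part~(1) is contained in Lemma~\ref{lem:group}. Part~(2) is the case of Part~(3) in which $B$ is a point.

For Part~(3), the group $\Pi \times \pi_1(B)$ has infinite cyclic center, generated by $(c,1)$. By Lemma~\ref{lem:group}, the elements $(a_0,1)$ and $(a_1,1)$ are non-conjugate square roots of $(c,1)$. Their centralizers contain $\pi_1(B)$. So, by Lemma~\ref{lem:classes}, these centralizers carry the classes $z_0 \times [B]$ and $z_1 \times [\mathrm{pt}]$, whose intersection number is $\pm 4$.

Let $P$ be a closed topological manifold homotopy equivalent to $M \times B$. Then $P$ is aspherical, orientable, and of the same dimension. A homotopy equivalence transports the group elements and the homology classes to $P$, and it preserves intersection numbers up to sign. By Theorem~\ref{thm:disjoint}, the manifold $P$ admits no non-trivial circle action.
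\end{proof}

\section{Proofs for Nielsen realization}\label{sec:nielsen_proofs}

We keep the notation of Section~\ref{sec:circle_proofs}. Both remaining results follow from one observation.

\begin{lem}\label{lem:suspension}
Let $B$ be a closed orientable aspherical manifold with centerless fundamental group. Then the homeomorphism $H \times \id_B$ of $N \times B$ is not realizable by an involution.
\end{lem}

\begin{proof}
Suppose it is realized by an involution $\theta$ of a closed manifold $N'$. Then $\cT(\theta)$ is a closed manifold homotopy equivalent to $\cT(H \times \id_B) = M \times B$. Since $\theta^2=\id$, the suspension flow on $\cT(\theta)$ has period two. So it defines a non-trivial circle action. This contradicts Theorem~\ref{thm:main}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nielsen}]
The manifold $N$ is smoothable by Lemma~\ref{lem:smooth}. Part~(1) is Proposition~\ref{prop:reflection}, and Part~(2) is in Lemma~\ref{lem:group}. Part~(3) is Lemma~\ref{lem:suspension} with $B$ a point.
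\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:model}]
Since $\alpha^2=\id$, we may form $\Gamma := \pi \rtimes_\alpha \Z/2$. It is word-hyperbolic, because $\pi$ has finite index in it. Suppose $\Gamma \times \pi_1(B)$ acts properly discontinuously on a contractible manifold $E$ of dimension $4+b$. The torsionfree subgroup $\pi \times \pi_1(B)$ acts freely. So its quotient $N'$ is a $(4+b)$-manifold homotopy equivalent to $N \times B$. As $H_{4+b}(N';\Z) \neq 0$, the manifold $N'$ is closed. The generator of $\Z/2$ descends to an involution of $N'$ that induces the outer class of $\alpha \times \id$. Maps between aspherical spaces are determined up to homotopy by the induced homomorphisms, taken up to conjugacy. So this involution realizes $H \times \id_B$, contrary to Lemma~\ref{lem:suspension}.
\end{proof}

\end{document}
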